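# Five-cycle double covers and perfect matching covers of highly cyclically connected cubic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cubic graph of sufficiently large cyclic edge-connectivity has a 5-cycle double cover and satisfies the Alon–Tarsi 7/5 conjecture. Its edges can be covered by a bounded number of perfect matchings, and three perfect matchings cover all but an arbitrarily small fraction of them. Using the recent thin tree theorem, we also prove the Fan–Raspaud conjecture for these graphs. The connectivity thresholds do not depend on the order or the oddness of the graph.

## 1. Introduction

A *circuit* is a connected 2-regular graph, and a *cycle* is an edge set in which all degrees are even. An edge cut is *cyclic* if both sides contain a circuit. A connected graph is *cyclically $c$-edge-connected* if every cyclic cut has at least $c$ edges.

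Jaeger and Swart [13] conjectured in 1980 that cyclically 7-edge-connected cubic graphs are 3-edge-colourable. This is open with any constant in place of 7. We prove several of its main consequences for a large constant.

### The problems and previous results

Let $G=(V,E)$ be a bridgeless cubic graph.

**Cycle double covers.** Celmins and Preissmann conjectured that $G$ has five cycles covering every edge exactly twice. OpenAI's proof of the cycle double cover conjecture gives eight cycles [21], and five remains open [12]. Five suffice if the oddness is at most 2 [11] or at most 4 [10], or if $G$ has a dominating circuit [23].

**Short cycle covers.** The Alon–Tarsi conjecture says that $E$ can be covered by cycles of total length at most $\frac75|E|$. The best bound I know for cubic graphs of large girth is $\frac{14}9|E|$, due to Candráková and Lukoťka [4].

**Perfect matching covers.** Berge conjectured that five perfect matchings cover $E$. It is open whether any constant number suffices, and the best general bound is logarithmic in $|V|$ [19]. The claw-free case was settled recently [25].

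**Three perfect matchings.** Let $\mu_3(G)$ be the least number of edges left uncovered by three perfect matchings. Kaiser, Král' and Norine [15] proved $\mu_3(G)\le\frac8{35}|E|$, and the conjectured bound is $\frac15|E|$. Máčajová and Mazák [17, Problem 2] ask for the best lower bound $m_3^{(c)}$ on $1-\mu_3(G)/|E|$ for cyclically $c$-edge-connected graphs other than the Petersen graph.

**The Fan–Raspaud conjecture** [7] says that $G$ has three perfect matchings with no common edge. It is known, for example, for oddness 2 [18], for $\mu_3\le6$ [22], and for claw-free graphs [24].

To my knowledge, none of these conjectures, nor the weak form of Berge's conjecture, was known under any constant lower bound on cyclic connectivity.

### New results

**Theorem 1.** There is a constant $c$ such that every cyclically $c$-edge-connected cubic graph has a 5-cycle double cover. Moreover, for every $\varepsilon>0$ there is a $c$ such that every cyclically $c$-edge-connected cubic graph is covered by three cycles of total length at most $(\frac43+\varepsilon)|E|$.

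**Theorem 2.** There are constants $c$ and $K$ such that the edges of every cyclically $c$-edge-connected cubic graph can be covered by $K$ perfect matchings.

**Theorem 3.** For every $\varepsilon>0$ there is a $c$ such that every cyclically $c$-edge-connected cubic graph has $\mu_3(G)\le\varepsilon|E|$. Thus $m_3^{(c)}\to1$ as $c\to\infty$.

**Theorem 4.** There is a constant $c$ such that for every perfect matching $M$ of a cyclically $c$-edge-connected cubic graph there are perfect matchings $M_1,M_2$ with $M\cap M_1\cap M_2=\emptyset$.

The constant $\frac43$ is optimal, since every vertex is incident with an edge covered at least twice. Theorems 1–3 use only classical results. Theorem 4 also uses the thin tree theorem, proved in a recent preprint [20]. The constants are large, and I do not obtain $K=5$. The conjectures remain open for general bridgeless cubic graphs.

### Method

The *core* of three perfect matchings consists of the edges not covered exactly once [22]. Jin and Steffen [14] bound the oddness by $\frac23\mu_3$, using the fact that every odd circuit of a complementary 2-factor must meet the core.

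Our constructions resemble cores. In Theorem 1 we fix a 2-factor and construct a cycle that reaches its odd circuits along prescribed routes. It is the core of three complements of cycles. For perfect matchings there is a fractional analogy. The core is the support of $\chi_{M_1}+\chi_{M_2}+\chi_{M_3}-\mathbf 1$, a vector with sum zero at every vertex, and we build real vectors with this property.

The routes come from Lemma 8, the main new tool. It provides many disjoint connected subgraphs, each passing close to every vertex.

## 2. Preliminaries

From now on $G=(V,E)$ is a cyclically $c$-edge-connected cubic graph on $n$ vertices. The constant $c$ is always chosen last, sufficiently large in terms of the other parameters.

The theorems are immediate for 3-edge-colourable graphs, so we exclude $K_4$, $K_{3,3}$ and the triple edge. It is then standard that **$G$ has girth at least $c$**.

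The distance between two edges is the least distance between their ends. For $x\in\mathbb R^E$ put $\partial x(v)=\sum_{e\ni v}x(e)$.

**Lemma 5.** Suppose $x\ge0$, $\partial x\equiv1$, and $x(C)\ge1$ for every cyclic cut $C$. Then $x$ is a convex combination of perfect matchings.

*Proof.* By Edmonds' theorem [6], it suffices to check $x(\delta X)\ge1$ whenever $|X|$ is odd. If the cut is not cyclic, we may assume that $G[X]$ is a forest, with colour classes $A,A'$. Then
$$1\le\big||A|-|A'|\big|=\Big|\sum_{v\in A}\partial x(v)-\sum_{v\in A'}\partial x(v)\Big|\le x(\delta X).\qquad\square$$

**Lemma 6.** Let $T$ be a tree with a proper colouring $s:V(T)\to\{\pm1\}$, and list its vertices in depth-first preorder. Let $b:V(T)\to\mathbb R$. Suppose that the sequence $s(v)b(v)$ has sum 0 and that all its prefix sums have absolute value at most $h$. Then there is $y:E(T)\to[-2h,2h]$ with $\partial y=b$.

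*Proof.* Give the edge between $w$ and its parent the value $s(w)\sum_z s(z)b(z)$, summed over the subtree rooted at $w$. This subtree is an interval of the order, which gives the bound. Summing at each vertex gives $\partial y=b$. $\square$

The next lemma follows from work of Aharoni and Berger [1]. We give a direct proof in the style of Haxell's argument for independent transversals [8].

**Lemma 7.** Let $\Delta\ge1$. Suppose a matroid has $2\Delta$ disjoint bases, and let $\Gamma$ be a graph of maximum degree at most $\Delta$ on its ground set. Then some base is a stable set of $\Gamma$.

*Proof.* Suppose not. Call $I$ *optimal* if it has maximum size among the sets that are both independent and stable.

A *chain* consists of an optimal $I$ and elements $x_1,\dots,x_t$, $t\ge0$, satisfying the following conditions. Here $Y_j$ is the set of neighbours of $x_j$ in $I$, and $Y_{<j}=\bigcup_{i<j}Y_i$.

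1. $x_j$ is not in the span of $I\setminus Y_{<j}$.
2. $x_j$ has no neighbour in $\{x_1,\dots,x_{j-1}\}\cup Y_{<j}$.
3. $Y_j\ne\emptyset$ for $j<t$.

The $Y_j$ are disjoint, so there are finitely many chains. Choose one with $(|Y_1|,\dots,|Y_t|,\infty)$ lexicographically least.

Suppose $t=0$ or $Y_t\ne\emptyset$, and put $Y=Y_{<t+1}$, so that $t\le|Y|$. Every base has at least $|Y|+1$ elements outside the span of $I\setminus Y$. Hence there are at least $2\Delta(|Y|+1)$ such elements. At most $2\Delta|Y|$ of them have a neighbour in $\{x_1,\dots,x_t\}\cup Y$. So the chain can be extended, contradicting its choice.

Thus $t\ge1$ and $Y_t=\emptyset$. Conditions 1 and 2 give $x_t\notin I$. The set $I+x_t$ is stable, so it contains a matroid circuit $C$. By condition 1, $C$ meets $Y_{<t}$. Take the least $r$ with $C\cap Y_r\neq\emptyset$, and choose $y\in C\cap Y_r$.

The set $I'=I-y+x_t$ is optimal. For $j\le r$, the sets $I'\setminus Y_{<j}$ and $I\setminus Y_{<j}$ have the same span, because $C$ avoids $Y_{<j}$. Also, $x_t$ is adjacent to none of $x_1,\dots,x_r$. Therefore $(I';x_1,\dots,x_r)$ is a chain with sets $Y_1,\dots,Y_{r-1},Y_r-y$, a contradiction. $\square$

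We call adjacent elements of $\Gamma$ *conflicting*.

## 3. Disjoint nets

Colouring at random and then connecting the colour classes is a known approach to packing connected dominating sets; see [5], where factors logarithmic in the order are lost. Here two applications of Lemma 7 avoid any dependence on the order.

For a partition $\mathcal P$ of $V(H)$, the multigraph $H/\mathcal P$ is obtained by identifying each part to a vertex and deleting loops.

**Lemma 8.** For every $k$ there are integers $D\ge2$ and $c_0$ with the following property. Let $H$ be a simple, cyclically $c_0$-edge-connected graph of maximum degree at most $5D$. For each vertex $v$, let $A_1(v),A_2(v)$ be sets of at least $D$ neighbours of $v$. Let $\mathcal P$ be a partition of $V(H)$ in which every part contains a circuit. Then there are:

* disjoint sets $W_1,\dots,W_k\subseteq V(H)$, each inducing a connected subgraph and meeting every $A_s(v)$;
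* a set $J\subseteq E(H)$ forming a spanning tree of $H/\mathcal P$, whose edges have no end in $\bigcup_i W_i$ and are pairwise at distance at least 3.

*Proof.* Take $D$ large in terms of $k$. Put $m=\lceil D^{9/10}\rceil$ and $\lambda=10D^{1/10}$.

**Step 1: colouring.** Colour the vertices independently and uniformly with $m$ colours. For each $v$ we require that

* both $A_1(v)$ and $A_2(v)$ contain at least three vertices of each colour, and
* $v$ has at most $\lambda$ neighbours of each colour.

By Chernoff's bounds, this fails at $v$ with probability $\exp(-\Omega(D^{1/10}))$. Each failure event is mutually independent of all but at most $25D^2$ others. By the Local Lemma [2], a suitable colouring exists. Let its classes be $Z_1,\dots,Z_m$.

**Step 2: connecting the last $m-k$ classes.** For $j>k$, every component of $H[Z_j]$ contains a circuit. Assign each vertex outside $Z_j$ to a component in which it has a neighbour. This defines a partition $\mathcal P_j$ of $V(H)$.

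Each of $H/\mathcal P_j$ and $H/\mathcal P$ is $c_0$-edge-connected or a single vertex. By the Nash-Williams–Tutte theorem, each has $\lfloor c_0/2\rfloor$ edge-disjoint spanning trees.

Take the direct sum of the graphic matroids of the $H/\mathcal P_j$, $j>k$, and of $m$ copies of $H/\mathcal P$. Let two elements conflict if their edges in $H$ are at distance at most 2. The conflict degree is bounded in terms of $D$. For large $c_0$, Lemma 7 gives spanning trees $T_j$ of $H/\mathcal P_j$ and spanning trees $J_1,\dots,J_m$ of $H/\mathcal P$, with all chosen edges pairwise at distance at least 3.

Let $S$ be the set of ends of the chosen edges. Every vertex has at most two neighbours in $S$. For $j>k$, let $R_j$ be the subgraph of $H$ induced by $Z_j$ and the ends of the edges of $T_j$. Then $R_j$ is connected and has maximum degree at most $\lambda+2$. Every vertex lies in at most two of the $R_j$.

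**Step 3: connecting the first $k$ classes disjointly.** For $i\le k$ put $Z_i'=Z_i\setminus S$. This set still meets every $A_s(v)$, and it is disjoint from every $R_j$.

Define a multigraph $K_i$ whose vertices are the components of $H[Z_i']$. For each $j>k$, each edge $ab$ of $R_j$, and each choice of neighbours $a',b'\in Z_i'$ of $a,b$ respectively, add an edge between the components of $a'$ and $b'$. Give it the *label* $ab$.

For fixed $j$, these edges form a connected spanning subgraph of $K_i$. Indeed, let $a',b'\in Z_i'$. Choose neighbours $a,b\in Z_j$ of them and an $a$–$b$ walk of positive length in $R_j$. Choosing a neighbour in $Z_i'$ for each interior vertex of the walk gives the required walk in $K_i$. Hence $K_i$ has $m-k$ edge-disjoint spanning trees.

Let $K_0$ be the spanning subgraph of $H/\mathcal P$ with edge set $J_1\cup\dots\cup J_m$, each edge being its own label.

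Take the direct sum of the graphic matroids of $K_0,\dots,K_k$, and let two elements conflict if their labels share a vertex. A vertex of $H$ occurs in the labels of at most $2k(\lambda+2)\lambda^2+1$ elements. So the conflict degree is $O(kD^{3/10})$, which is less than $(m-k)/2$ for large $D$. Lemma 7 gives spanning trees of $K_0,\dots,K_k$ whose labels are pairwise vertex-disjoint.

Let $J$ be the tree in $K_0$. Let $W_i$ consist of $Z_i'$ and the vertices in the labels of the tree in $K_i$. These sets have the stated properties. $\square$

### Segments and nets in $G$

Fix $k$, and take $D$ from Lemma 8. Let $M$ be a perfect matching of $G$ and let $F=E\setminus M$. The *partner* of a vertex is its neighbour in $M$.

Partition the vertices of each circuit of $F$ into paths with between $2D$ and $4D$ vertices, called *segments*. Let $H$ be obtained from $G$ by contracting every segment. For large $c$, the girth of $G$ ensures that $H$ is simple and that every circuit of $F$ becomes a circuit of $H$. A segment $P$ has degree $|V(P)|+2\le5D$. Cyclic cuts of $H$ are cyclic cuts of $G$.

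Let $A_1(P)$ and $A_2(P)$ consist of the segments containing the partners of the first $D$ and the last $D$ vertices of $P$, respectively. Let $\mathcal P$ be given by the circuits of $F$. Apply Lemma 8, and let $G_i$ be the subgraph of $G$ induced by the segments in $W_i$. We call $G_1,\dots,G_k$ *nets*. They satisfy:

**(N1)** The nets are connected and pairwise vertex-disjoint.

**(N2)** For each segment and each $i$, one of its first $D$ vertices and one of its last $D$ vertices have their partners in $G_i$. In particular, every vertex is within distance $\ell:=4D$ of every net.

**(N3)** There is a set $J\subseteq M$ forming a spanning tree of $G/F$. Its edges have no end in a net and are pairwise at distance at least 3 in $H$.

## 4. Proof of Theorem 1

Take $k\ge2$ nets, numbered so that $G_1$ has at most $n/k$ vertices.

The 2-factor $F$ has an even number of odd circuits. Hence the tree $J$ contains a set $I$ such that each circuit $C$ of $F$ contains a number of ends of $I$ congruent to $|V(C)|$ modulo 2.

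Each circuit of $F$ then contains an even number of ends of $M\setminus I$. Adding alternate arcs between these ends extends $M\setminus I$ to a cycle $Y$. The cycles
$$Y_1=F,\qquad Y_2=Y,\qquad Y_3=F\triangle Y$$
avoid $I$ and cover every other edge exactly twice.

**Claim.** There are cycles $C_1,C_2$ with $C_1\cap C_2=I$ and $|C_1|\le n/k+16Dn/c$.

*Proof.* Let $a$ be an end of an edge of $I$, and let $P$ be its segment. Choose a direction along its circuit so that $a$ is not among the last $D$ vertices of $P$. Let $P^-$ be the preceding segment. We construct two paths from $a$, one to $G_1$ and one to $G_2$.

The first path follows $F$ backwards into $P^-$. If $P^-$ lies in $G_1$ or $G_2$, it stops on entering $P^-$. Otherwise it continues within $P^-$ to a vertex whose partner is in $G_1$, and ends with that matching edge.

The second path follows $P$ forwards to one of its last $D$ vertices whose partner is in the other of $G_1,G_2$, and ends with that matching edge. Both paths exist by (N2).

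By (N3), the pairs $\{P,P^-\}$ for different ends $a$ are disjoint. For the two ends of one edge, this holds because they lie on different circuits of $F$. So no edge of $F$ is used twice. A matching edge used by a path has exactly one end outside $G_1\cup G_2$, and that end determines the path. Thus all the paths are edge-disjoint. They use no edge of $I$, $G_1$ or $G_2$.

Adding to $G_i$ the paths that end in it gives two edge-disjoint connected subgraphs of $G-I$, both containing $V(I)$. Since $|V(I)|$ is even, the $i$th subgraph contains an edge set $Q_i$ whose set of odd-degree vertices is $V(I)$. Put $C_i=Q_i\cup I$.

Finally, $|I|\le n/c$, and every vertex of $C_1$ lies in $G_1$ or in one of the segments $P,P^-$. A cycle in a cubic graph has as many edges as non-isolated vertices, so the bound follows. $\square$

In the language of cores, the complements of $Y_1$, $Y_2\triangle C_1$ and $Y_3$ have core exactly $C_1$.

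We finish with a standard construction (see [9]). Put $Q=C_1\triangle C_2$ and consider the five cycles
$$C_1,\quad C_2,\quad Y_1\triangle Q,\quad Y_2\triangle Q,\quad Y_3\triangle Q.$$
An edge of $I$ lies in the first two only. An edge of $Q$ lies in one of the first two and one of the last three. Every other edge lies in neither of the first two and in two of the last three. So this is a 5-cycle double cover.

The cycles $F,Y,C_1$ cover $E$ and have total length at most
$$2n+\frac nk+\frac{16Dn}c.$$
As $2n=\frac43|E|$, choosing $k$ and then $c$ large proves the second statement. $\square$

## 5. Proof of Theorem 2

Take $k=34$ nets, and assume $c>100\ell$. Note that $\ell\ge8$.

**Classes of edges.** Greedily partition $E$ into a bounded number of classes so that edges in the same class are at distance more than $40\ell$. The two ends of an edge meet at most two nets. Refine the partition so that, for each class, there are 32 nets avoiding the ends of all its edges.

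It suffices to cover one class $U$ by a bounded number of perfect matchings. Let $T_1,\dots,T_{32}$ be spanning trees of its 32 nets. Fix a proper colouring $s_i:V(T_i)\to\{\pm1\}$ and a depth-first preorder of each.

**Alternating paths.** Let $e=uv\in U$. The ball of radius $2\ell+5$ about $e$ is a tree, which we view as two binary trees rooted at $u$ and $v$. Number the 32 vertices at depth 5 on each side.

The subtree rooted at the $i$th such vertex meets $T_i$: descend $\ell$ more steps and apply (N2). So there is a path $P_{e,i}$ in this ball that passes through $e$ and through the $i$th depth-5 vertex on each side, and whose ends $u_{e,i},v_{e,i}$ lie in $T_i$. Paths belonging to different edges of $U$ are vertex-disjoint.

Let $p_{e,i}\in\mathbb R^E$ alternate between $+1$ and $-1$ along $P_{e,i}$, with value $+1$ on $e$, and vanish elsewhere. Then $\partial p_{e,i}$ is $\pm1$ at the two ends and zero elsewhere.

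Split $U$ into at most $2^{64}$ subclasses according to the signs
$$s_i(u_{e,i})\,\partial p_{e,i}(u_{e,i}),\qquad s_i(v_{e,i})\,\partial p_{e,i}(v_{e,i})\qquad(1\le i\le32).$$
We may thus assume that these signs do not depend on $e\in U$. Every edge lies in a perfect matching, by Lemma 5 applied to $x\equiv\frac13$. At the cost of three more matchings, we may therefore assume that 4 divides $|U|$.

**Balancing.** Fix $i$. Order $U$ by the positions of the vertices $u_{e,i}$ in $T_i$, and cut this order into consecutive blocks of four. Do the same using the vertices $v_{e,i}$.

The blocks are the vertices of a 4-regular bipartite multigraph with edge set $U$. By König's edge-colouring theorem, there is a map $\kappa_i:U\to\{1,2,3,4\}$ taking each value exactly once on every block.

Fix $a=(a_1,\dots,a_{32})\in\{1,2,3,4\}^{32}$. We will find a perfect matching containing
$$U_a=\{e\in U:\kappa_i(e)=a_i\text{ for all }i\}.$$
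The $4^{32}$ sets $U_a$ partition $U$, so this will complete the proof.

Put $\alpha_i(e)=1$ if $\kappa_i(e)=a_i$, and $\alpha_i(e)=-\frac13$ otherwise. On each block, $\alpha_i$ has sum zero and partial sums in $[-1,1]$. Let $p_i=\sum_{e\in U}\alpha_i(e)p_{e,i}$.

Then $\partial p_i$ is supported on $V(T_i)$ and satisfies the hypothesis of Lemma 6 with $h=2$. So there is $y_i$, supported on $E(T_i)$, with $\partial y_i=\partial p_i$ and $|y_i|\le4$. Define
$$x=\frac13\mathbf 1+\frac1{48}\sum_{i=1}^{32}(p_i-y_i).$$
Clearly $\partial x\equiv1$.

Call an edge *exceptional* if it is adjacent to an edge of $U$. No $T_i$ contains an exceptional edge or an edge of $U$. Therefore:

* For $e\in U$ we have $x(e)\ge\frac13-\frac{32}{3\cdot48}=\frac19$, and $x(e)=1$ if $e\in U_a$.
* An exceptional edge lies on 16 paths, so its value is at least $\frac13-\frac{16}{48}=0$.
* Any other edge lies on at most 8 paths and at most one tree, so its value is at least $\frac13-\frac{8+4}{48}=\frac1{12}$.

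**Cyclic cuts.** We claim that every cyclic cut $\delta X$ has at least 12 non-exceptional edges. Suppose it has at most 11. Take a subpath $Q$ of length $36\ell$ of a circuit in $G[X]$. By the girth assumption, $Q$ is a shortest path in $G$.

The exceptional edges within distance $\ell$ of $Q$ are all adjacent to the same edge of $U$. Otherwise two edges of $U$ would be at distance at most $38\ell+2$. So at most 15 cut edges are within distance $\ell$ of $Q$. Each of them is within distance $\ell$ of at most $2\ell+2$ vertices of $Q$.

Since $15(2\ell+2)<36\ell$, some vertex of $Q$ has its entire ball of radius $\ell$ inside $X$. By (N2), $X$ meets every $T_i$. The same holds for $V\setminus X$. Thus all 32 trees cross the cut, a contradiction.

Hence $x(\delta X)\ge1$ for every cyclic cut. By Lemma 5, $x$ is a convex combination of perfect matchings. Each matching with positive coefficient contains $U_a$. $\square$

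## 6. Proof of Theorem 3

We need a routine instance of the partial colouring method of Beck and Spencer (see [2]). A *signed order* on a finite set is a linear order together with a sign $\pm1$ for each element. Sums in a signed order are taken with these signs.

**Lemma 9.** Let $0<\eta<1$, let $k$ be sufficiently large in terms of $\eta$, and let $N\ge k^2$. Given $2k$ signed orders on an $N$-element set, there is $\alpha\in\{0,\pm1\}^N$ with at most $\eta N$ zeros such that, in each order, the total sum is zero and every prefix sum has absolute value at most $k^{3/4}$.

*Proof.* Put $h=k^{3/4}$ and $q=\lceil k^{4/3}\rceil$. Cut each order into consecutive blocks of size $q$, allowing the last to be shorter. There are $b\le4kN/q$ blocks.

Call $\sigma\in\{\pm1\}^N$ *good* if every prefix sum within every block has absolute value at most $h$. For uniformly random $\sigma$, a given block violates this with probability at most $2q\exp(-h^2/2q)=\exp(-\Omega(k^{1/6}))$. Each block meets at most $2kq$ others. By the Local Lemma, $\sigma$ is good with probability at least $(1-\frac1{2kq+1})^b\ge2^{-b}$.

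There are at most $(q+1)^b$ possible lists of block sums. So some family of good vectors with identical block sums has size at least
$$2^N(2q+2)^{-b}>2^Ne^{-\eta^2N/8},$$
provided $k$ is large.

Kleitman's theorem [16] says that a subset of the $N$-cube of Hamming diameter at most $2r<N$ has size at most $\sum_{j\le r}\binom Nj$. For $r=\lceil(1-\eta)N/2\rceil$ and $N\ge4/\eta$, this sum is at most $2^Ne^{-\eta^2N/8}$. Hence two members $\sigma,\sigma'$ of our family differ in at least $(1-\eta)N$ coordinates. Take $\alpha=(\sigma-\sigma')/2$. $\square$

Assume $\varepsilon<1$ and put $\eta=\varepsilon/4$. Choose $k$ large enough for Lemma 9 and so that
$$\gamma:=\frac{4k^{3/4}+2}{k}\le\frac\eta3.$$
Take $k$ nets. In each, fix a spanning tree $T_i$, a proper colouring $s_i:V(T_i)\to\{\pm1\}$ and a depth-first preorder.

**Runs.** Put $r=\lceil5/\eta\rceil$. On every circuit of $F$, group consecutive segments into paths of $r$ segments each, called *runs*, leaving fewer than $r$ segments unused. For large $c$, the number $N$ of runs satisfies $k^2\le N\le n/(2Dr)$.

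An edge of a run is *inner* if it has no end in the first or last segment of that run. The number of edges of $F$ that are not inner is at most
$$10DN+\frac{5Drn}c\le2\eta n.$$

Fix alternating signs on the edges of each run $R$. For each $i$, use (N2) to choose a vertex in its first segment and a vertex in its last segment whose partners lie in $T_i$. The subpath between them, extended by the two matching edges, is a path with both ends in $T_i$. Let $p_{R,i}$ be the alternating $\pm1$ vector on this path that agrees with the signs on $R$.

Each edge of $M$ lies on at most two of all these paths. Each edge of $F$ lies on at most $k$. An inner edge lies on exactly $k$, always with the same sign.

**Balancing.** For each $i$, order the runs by the positions in $T_i$ of the first ends $w$ of their paths, and give $R$ the sign $s_i(w)\partial p_{R,i}(w)$. Do the same for the last ends. Apply Lemma 9 to these $2k$ signed orders, and put $p_i=\sum_R\alpha_Rp_{R,i}$.

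Lemma 6 gives $y_i$, supported on $E(T_i)$, with $\partial y_i=\partial p_i$ and $|y_i|\le4k^{3/4}$. Put
$$d=\frac1k\sum_{i=1}^k(p_i-y_i).$$
Then $\partial d\equiv0$. Since the trees are disjoint, $|d(e)|\le\chi_F(e)+\gamma$ for every edge $e$. Also $|d(e)|\ge1-\gamma$ if $e$ is an inner edge of a run with $\alpha_R\ne0$.

The two vectors
$$x_\pm=\frac{1-\eta}2(\chi_F\pm d)+\frac\eta3\mathbf 1$$
satisfy $\partial x_\pm\equiv1$ and $x_\pm\ge\eta/6$. If $c\ge6/\eta$, Lemma 5 gives random perfect matchings $M_\pm$ with edge probabilities $x_\pm$.

On an inner edge of a run with $\alpha_R\neq0$, one of $x_+,x_-$ is at least $(1-\eta)(1-\gamma/2)\ge1-2\eta$. Such an edge is therefore missed by $M_+\cup M_-$ with probability at most $2\eta$. The runs with $\alpha_R=0$ contain at most $\eta N\cdot4Dr\le2\eta n$ edges.

The expected number of edges outside $M\cup M_+\cup M_-$ is thus at most $6\eta n=\varepsilon|E|$. $\square$

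## 7. Proof of Theorem 4

We use the following result.

**Thin tree theorem** [20]. There is a constant $C$ such that every $r$-edge-connected loopless multigraph with at least two vertices has a spanning tree containing at most a $C/r$ fraction of every edge cut.

Fix an integer $r\ge18C$. Take $D$ from Lemma 8 with $k=6r$. Form $F=E\setminus M$, the segments and $H$ as in Section 3.

**A thin set of edges.** Choose $s:V\to\{\pm1\}$, proper on each segment, so as to maximise the number of edges whose ends have different signs. Let $B$ be the spanning subgraph of $H$ formed by these edges.

The graph $B$ contains at least half of every cut of $H$, since otherwise reversing all signs on one side would improve $s$. So $B$ has minimum degree at least $D$ and is cyclically $\lfloor c/2\rfloor$-edge-connected.

Apply Lemma 8 to $B$, taking $A_1(v)=A_2(v)$ to be the whole neighbourhood and $\mathcal P$ to have one part. Group the resulting sets $W_i$ into three unions $X_1,X_2,X_3$ of $2r$ sets each.

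For $j=1,2,3$, let $B_j=B[X_j]$, and let $B_j'$ be the spanning subgraph of $B$ formed by the edges with at least one end in $X_j$. In either graph, the edges meeting a given $W_i\subseteq X_j$ form a connected spanning subgraph. An edge meets at most two of the $W_i$, so both graphs are $r$-edge-connected.

Take thin spanning trees $T_j$ of $B_j$ and $T_j'$ of $B_j'$. The union $T$ of these six trees contains at most one third of every cut of $B$, and hence of every cut of $H$. Put $U=T\cap M$.

**Claim 1.** Some perfect matching $M_1$ avoids $U$.

*Proof.* As in [3], we combine thinness with Hoffman's circulation theorem. Orient each edge of $B$ from its positive end to its negative end. Every cut of $B$ has at least twice as many edges outside $U$ as in $U$. By Hoffman's theorem, $B$ has a circulation $f$ with $f=-1$ on $U$ and $|f|\le\frac12$ elsewhere.

Extend $f$ by zero to $E$. Conservation at a segment $P$ says that $\sum_{v\in V(P)}s(v)\partial f(v)=0$. Also $\sum_{v\in V(P)}|\partial f(v)|\le5D$. Applying Lemma 6 to every segment gives $y$, supported inside the segments, with $\partial y=\partial f$ and $|y|\le10D$.

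Put $t=1/(50D)$ and
$$x=\frac{1-t}2\chi_F+t(\chi_M+f-y).$$
Then $\partial x\equiv1$. Moreover, $x=0$ on $U$, $x\ge\frac14$ on $F$, and $x\ge1/(100D)$ on $M\setminus U$.

A cyclic cut with at least four edges of $F$ has weight at least 1. Any other cyclic cut has at most two edges of $F$, so it splits at most two segments. Moving these segments wholly to one side alters the cut in at most $20D$ edges and produces a cut of $H$. The original cut therefore has at least
$$\tfrac23(c-20D)-20D\ge100D$$
edges outside $U$, and again has weight at least 1. The claim follows from Lemma 5. $\square$

**Claim 2.** Every cyclic cut of $G$ contains at least three edges of $F\cup U$.

*Proof.* Suppose a cyclic cut contains at most two. It then splits at most two segments. Each side has at least $c>20D$ vertices, so it contains at least three whole segments.

Let $L_j$ be the subgraph of $G$ formed by the segments in $X_j$ and the edges of $T_j$. The graphs $L_1,L_2,L_3$ are connected and vertex-disjoint, and their edges lie in $F\cup U$.

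Suppose one side misses $L_j$. Each whole segment on that side is joined to $L_j$ by an edge of $T_j'$. This gives three cut edges in $F\cup U$, a contradiction. So both sides meet every $L_j$. Then all three $L_j$ cross the cut, again a contradiction. $\square$

Let $F_1=E\setminus M_1$, so that $U\subseteq F_1$. For every cyclic cut $\delta X$, the number $|\delta X\cap F|+|\delta X\cap F_1|$ is even, and by Claim 2 it is at least 3. Hence it is at least 4.

By Lemma 5, the vector $\frac14(\chi_F+\chi_{F_1})$ is a convex combination of perfect matchings. It vanishes on $M\cap M_1$. So any matching $M_2$ with positive coefficient satisfies $M\cap M_1\cap M_2=\emptyset$. $\square$
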